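\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cV}{\mathcal V}
\newcommand{\re}{\operatorname{Re}}

\title{Global regularity of the nonlinear Dirac equation\\ in the nonrelativistic limit regime\\ beyond the Schr\"odinger blow-up time}
\author{Claude}
\date{Autonomous unpublished manuscript}

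\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional cubic Dirac equation with the on-site nonlinearity of a honeycomb lattice, and with all nearby couplings, when the speed of light $1/\eps$ is large. Its limit as $\eps\to0$ is the mass-critical focusing Schr\"odinger equation, whose solutions can blow up once their mass reaches that of the ground state. We prove that the Dirac equation arrests this collapse. For equivariant $H^2$ data whose charge exceeds the ground state mass by at most a fixed small amount, the solution is global for all sufficiently small $\eps$. Its amplitude is bounded for all time by $C\eps^{-1}(\eta^{1/2}+\delta^{c})$, where $\eta$ is the excess charge and $\delta$ measures $\eps$ and the deviation from the on-site coupling. The result covers an open set of equivariant data whose Schr\"odinger evolution blows up. For arbitrary total charge, we show that a singularity requires strictly more than the ground state mass to enter a disc of radius $O(\eps)$. The Dirac energy is not coercive, and the proof uses no uniform global Sobolev bound.
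\end{abstract}

\section{Introduction}

Dirac equations with a cubic self-interaction were introduced as models of classical spinor fields. They also describe wave envelopes near the conical points of a honeycomb lattice, in optics and in Bose--Einstein condensates \cite{AZ,HC}, and they acquire a mass term when a gap is opened \cite{BC}. In two dimensions, in the dimensionless form used by Bao, Cai, Jia and Yin \cite{BCJY} and without external potentials, the nonlinear Dirac equation (NLDE) is
\begin{equation}\label{NLDE}
i\partial_t\Phi=\Big[-\frac i\eps(\sigma_1\partial_1+\sigma_2\partial_2)+\frac1{\eps^2}\sigma_3\Big]\Phi+N(\Phi),\qquad \Phi(0)=\Phi_0,\qquad x\in\R^2 .
\end{equation}
Here $\Phi=(u,v)^T\in\mathbb C^2$, the $\sigma_j$ are the Pauli matrices, $0<\eps\le1$ is the inverse speed of light, and $N(\Phi)=[\lambda_1(\Phi^*\sigma_3\Phi)\sigma_3+\lambda_2|\Phi|^2I_2]\Phi$. If $\lambda_1+\lambda_2\ne0$, we may rescale the amplitude, and if necessary replace $\Phi$ by $\sigma_1\overline\Phi$, so that $\lambda_1+\lambda_2=-1$. With $\lambda=\lambda_2-\lambda_1$ and $\cC(z)=|z|^2z$ we then have
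\begin{equation}\label{N}
N(\Phi)=N_0(\Phi)+\lambda\,(|v|^2u,\,|u|^2v)^T,\qquad N_0(\Phi)=-(\cC(u),\,\cC(v))^T .
\end{equation}
The case $\lambda=0$ is the on-site nonlinearity of the lattice models, and $\lambda=1$ is the Soler model. The charge $\|\Phi\|_{L^2}^2$ and the energy are conserved. The energy is unbounded above and below, while the critical space at high frequencies is $\dot H^{1/2}$, so these laws do not control regularity.

If $\Phi_0=(u_0,0)^T$, then as $\eps\to0$ the function $e^{it/\eps^2}u$ is governed by the nonlinear Schr\"odinger equation (NLSE)
\begin{equation}\label{NLS}
i\partial_tu=-\tfrac12\Delta u-|u|^2u,\qquad H(u)=\tfrac12\int_{\R^2}\big(|\nabla u|^2-|u|^4\big)\,dx .
\end{equation}
Its $H^1$ solutions are global below the ground state mass \cite{W}. Just above that mass there is an open set of data which blow up in finite time \cite{G,MR}.

The limit $\eps\to0$ has been justified on intervals where the limiting solution is regular; see \cite{Naj,MNO}. The error estimates in \cite{BCJY} are stated for times below the lifespan of the NLDE, under bounds on the solution that are uniform in $\eps$. The later uniformly accurate methods \cite{BCY,CW,LMZ} rest on hypotheses of the same kind. For null nonlinearities, global existence is known for small critical data \cite{BH}, also uniformly in $\eps$ \cite{CH}. Candy, Herr and Nakanishi \cite{CHN} recently constructed large scattering solutions for small $\eps$ from dispersive solutions of the limiting equation. Local decay of small equivariant solutions is studied in \cite{HMM}. In the other direction, Dong and Zhao \cite{DZ} proved that smooth solutions of the three-dimensional Soler model can blow up.

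These results leave open what the NLDE does when its limit collapses. Computations show width oscillations without collapse in one two-dimensional Dirac model \cite{CKSCL}, and collapse of unstable solitary waves in another \cite{CKAS}. Formal modulation theory predicts that many small conservative corrections to \eqref{NLS} stop the collapse \cite{FP}. This is a theorem for saturated nonlinearities \cite{M} and for full off-axis corrections \cite{DLS}, where a conserved quantity controls the $H^1$ norm. The NLDE has no such quantity.

In this paper we prove that the collapse is arrested, for all time, for equivariant data of slightly supercritical charge and $\lambda$ near $0$. To our knowledge this is the first global existence theorem for the NLDE that includes data whose nonrelativistic limit blows up. The mechanism is simple. As the solution concentrates, its lower component takes up charge of order $\eps^2\|\nabla u\|_{L^2}^2$, which makes the upper component subcritical. The difficulty is that a concentrated core may emit negative energy waves for an arbitrarily long time, and their cumulative effect is not known to be small. We avoid estimating it by three steps:
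\begin{itemize}
\item[(i)] we show that a solution of small amplitude on the Compton scale $\eps$ has almost no incoming waves, however long its history;
\item[(ii)] we show that its negative energy part is pointwise determined by its positive energy part, to any polynomial accuracy;
\item[(iii)] we use a virial identity to find a recent time at which the core has small energy, and we show that this energy cannot grow afterwards.
\end{itemize}
Several ideas come from the Schr\"odinger literature. Step (i) is inspired by the radial regularity arguments in \cite{Tao,KTV} and the long-time Strichartz estimates in \cite{Dod}. Step (ii) combines the Foldy--Wouthuysen transform \cite{FW}, the usual iterative construction of a slow manifold, and the scattering theorem of \cite{KSV}. Step (iii) uses a localized virial identity as in \cite{OT}, and the pattern of finding a good time and then removing the radiation follows \cite{Tao,DM}.

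Section 2 states the results. Sections 3, 4 and 5 carry out steps (i), (ii) and (iii), and Section 6 draws conclusions. The proofs of the auxiliary estimates are in Appendices A--C. We write $\|\cdot\|_p$ for the norm of $L^p(\R^2)$, $\|\cdot\|=\|\cdot\|_2$, and $B_R=\{|x|\le R\}$. The symbol $O_X(a)$ denotes a function whose norm in $X$ is $O(a)$. Constants in $\lesssim$ may depend on the vorticity, the bound on the charge and fixed exponents, but never on the small parameters or on time.

\section{Global regularity and a concentration criterion}

\subsection{The setting}

In polar coordinates $(r,\theta)$, a function has \emph{vorticity} $\ell\in\mathbb Z$ if it equals $e^{i\ell\theta}$ times a function of $r$. A spinor has vorticity $\ell$ if its two components have vorticities $\ell$ and $\ell+1$. This class is preserved by \eqref{NLDE}, and $\ell=0$ is the usual radial ansatz. Let $M_\ell$ be the largest constant such that
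\begin{equation}\label{GN}
M_\ell\|f\|_4^4\le\|f\|^2\|\nabla f\|^2\qquad\text{for all $f\in H^1$ of vorticity }\ell .
\end{equation}
Thus $M_0\approx5.85$ is the mass of the ground state of \eqref{NLS} \cite{W}.

The NLDE is locally well posed in the algebra $H^2$. The Gagliardo--Nirenberg inequality gives
\begin{equation}\label{cont}
\tfrac d{dt}\|\nabla^2\Phi\|\lesssim\|\Phi\|_\infty^2\|\nabla^2\Phi\|
\end{equation}
uniformly in $\eps$. Hence a solution continues, with any additional Sobolev regularity of its datum, as long as it is bounded. The function $\psi(t,x)=\eps\Phi(\eps^2t,\eps x)$ has the same charge as $\Phi$ and solves
\begin{equation}\label{one}
i\partial_t\psi=D\psi+N(\psi),\qquad D=\begin{pmatrix}1&\cD^*\\ \cD&-1\end{pmatrix},\qquad \cD=-i(\partial_1+i\partial_2).
\end{equation}

\subsection{The main results}

\begin{theorem}\label{T1}
For every $\ell\in\mathbb Z$ there is $K\ge1$ with the following property. Let $\Phi_0\in H^2$ have vorticity $\ell$, and put
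\[
\eta=\big(\|\Phi_0\|^2-M_\ell\big)_+,\qquad \delta=\eps\|\nabla\Phi_0\|_{H^1}+|\lambda| .
\]
If $\eta\le K^{-3}$ and $\delta\le K^{-K}$, then the solution of \eqref{NLDE} exists in $H^2$ for all $t\ge0$, and
\begin{equation}\label{amp}
\sup_{t\ge0}\|\Phi(t)\|_\infty\le\eps^{-1}\max\big\{\sqrt{K\eta},\ \delta^{1/K}\big\}.
\end{equation}
\end{theorem}

No assumption is made on the energy, on spatial decay, or on how the charge is divided between the two components. The theorem is a consequence of the following criterion, in which the total charge is arbitrary.

\begin{theorem}\label{T2}
For every $\ell\in\mathbb Z$ and $\cM>0$ there is $K\ge1$ with the following property. Let $0<\mu\le1/K$, and let $\psi\in C([0,T];H^2)$ be a solution of \eqref{one} of vorticity $\ell$ such that
\begin{equation}\label{hyp}
\|\psi(0)\|^2\le\cM,\qquad \|\nabla\psi(0)\|_{H^1}+|\lambda|\le\mu^K,\qquad
\sup_{0\le t\le T}\int_{|x|\le\mu^{-K}}|\psi|^2dx\le M_\ell+\frac{\mu^2}K .
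\end{equation}
Then $\|\psi(t)\|_\infty\le\mu$ for $0\le t\le T$.
\end{theorem}

To obtain Theorem \ref{T1}, take $\cM=M_\ell+1$ and $\mu=\max\{\sqrt{K\eta},\delta^{1/K}\}$, and use charge conservation and \eqref{cont}.

\begin{remark}
Take $\mu=1/K$ in Theorem \ref{T2}. For any fixed equivariant datum and small $\eps$ and $|\lambda|$, a solution of \eqref{NLDE} can blow up only if more than $M_\ell+K^{-3}$ of its charge enters the disc of radius $K^K\eps$.
\end{remark}

\begin{corollary}\label{Cor}
Let $K$ be as in Theorem \ref{T1} and $|\lambda|<K^{-K}$. Let $\Phi_0=(u_0,0)^T$, where $u_0\in H^2$ has vorticity $\ell$ and
\[
|x|u_0\in L^2,\qquad H(u_0)<0,\qquad \|u_0\|^2<M_\ell+K^{-3}.
\]
Then the solution of \eqref{NLS} blows up at a finite time $T_0$. The solution of \eqref{NLDE} is global for all small $\eps$, and $\sup_{0\le t\le T_0}\|\Phi(t)\|_\infty\to\infty$ as $\eps\to0$.
\end{corollary}

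Such $u_0$ form an open subset of the functions of vorticity $\ell$ in $H^2\cap L^2(|x|^2dx)$. It is nonempty because \eqref{GN} is sharp.

\begin{proof}
The first statement is Glassey's theorem \cite{G}, and the second follows from Theorem \ref{T1}. Suppose that $\Phi$ is bounded on $[0,T_0]\times\R^2$ along a sequence $\eps\to0$. By \eqref{cont} it is bounded in $H^2$ there. Comparison of symbols shows that, for $t\le T_0$, the linear propagator of \eqref{NLDE} differs from $e^{-it\sigma_3(\eps^{-2}-\Delta/2)}$ by $O(\eps)$ as a map from $H^2$ to $L^2$. Also $N$ commutes with $e^{it\sigma_3/\eps^2}$. By the Duhamel formula and Gronwall's inequality, for each $t<T_0$ the spinor $e^{it\sigma_3/\eps^2}\Phi(t)$ converges in $L^2$ to $(u(t),0)^T$, where $u$ solves \eqref{NLS}. Hence $u$ is bounded in $H^2$ on $[0,T_0)$, a contradiction.
\end{proof}

\section{Frequency localization and outgoing waves}

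\subsection{The bootstrap assumptions}

The rest of the paper proves Theorem \ref{T2} by contradiction. Suppose that for every integer $K$ there is a counterexample $\psi=\psi_K$ with $\mu=\mu_K\le1/K$. We drop the index, and all asymptotic statements refer to $K\to\infty$. We write $O(\mu^\infty)$ for a quantity that is $O(\mu^b)$ for each fixed $b$. From now on
\[
\delta=\mu^K=O(\mu^\infty),\qquad \eta=\mu^2/K=o(\mu^2),\qquad \rho=\mu^{1/21}.
\]
Let $[0,T_*]$ be the largest interval on which
\[
(A)\quad\|\psi(t)\|_\infty\le\mu,\qquad\qquad (B)\quad\sup_{R\ge1}R^{-1/16}\|\nabla\psi(t)\|_{L^2(B_R)}\le1 .
\]
Both left sides are continuous in $t$. Since the conclusion of the theorem fails, $T_*<T$, and equality holds in (A) or (B) at $t=T_*$. Agmon's inequality $\|\psi\|_\infty^2\lesssim\|\psi\|\|\nabla^2\psi\|$ and \eqref{cont} give $\|\nabla^2\psi\|\le2\delta$ for $t\le c/\delta$. Therefore $T_*\ge c/\delta$, which exceeds every fixed power of $1/\mu$.

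Let $\Lambda=(1-\Delta)^{1/2}$ and $\Pi_\pm=\frac12(1\pm D\Lambda^{-1})$. Let $P_{\le k}$ be a smooth radial frequency cutoff, with values in $[0,1]$, equal to one for $|\xi|\le k$ and to zero for $|\xi|\ge2k$. Put $P_{>k}=1-P_{\le k}$ and $P_{\le\infty}=1$. For dyadic $R\ge2$ put $A_R=B_R\setminus B_{R/2}$, and put $A_1=B_1$. We shall often use the radial Sobolev inequality
\begin{equation}\label{rad}
|x|\,|f(x)|^2\lesssim\|f\|\,\|\nabla f\|\qquad\text{if $|f|$ is radial.}
\end{equation}

\subsection{The estimates}

The following three results are proved in Appendix A. The first says that the nonlinearity is weak away from the origin.

\begin{lemma}\label{Lext}
For dyadic $R\ge1$, intervals $J\subset[0,T_*]$ with $|J|\le R$, and $\mu\le k\le\infty$,
\begin{equation}\label{ext}
\int_J\|P_{\le k}\psi(t)\|^2_{L^\infty(A_R)}\,dt\lesssim b_R:=\min\{R\mu^2,R^{-1/4}\}.
\end{equation}
In particular $\sum_Rb_R\lesssim\mu^{2/5}$.
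\end{lemma}

\begin{proposition}\label{Pfreq}
Uniformly on $[0,T_*]$, the left side of $(B)$ is $o(1)$ and $\|P_{>\rho/8}\psi(t)\|_\infty=O(\mu^\infty)$.
\end{proposition}

Consequently
\begin{equation}\label{hit}
\|\psi(T_*)\|_\infty=\mu ,
\end{equation}
and this is what we shall contradict. Put $\phi=P_{\le\rho}\psi$. We have $P_{>\rho}N(\psi)=P_{>\rho}[N(\psi)-N(P_{\le\rho/8}\psi)]$ and $|\lambda|\le\delta$. Proposition \ref{Pfreq} therefore gives
\begin{equation}\label{phi}
\|\psi-\phi\|_\infty=O(\mu^\infty),\qquad i\partial_t\phi=D\phi+N_0(\phi)+O_{L^2}(\mu^\infty).
\end{equation}
The error in the equation is supported at frequencies $|\xi|\le6\rho$.

The third result says that whatever $\phi(t_0)$ contains above a very low frequency $\nu$ moves away from the origin under the free flow, and then hardly interacts with the solution.

\begin{lemma}\label{Lout}
Let $\nu=\mu^a$ with $a\ge1$ fixed, and let $t_0\in[0,T_*]$. There is a solution $h_{t_0}$ of $i\partial_th=Dh$, of vorticity $\ell$ and with Fourier support in $B_{2\rho}$, such that
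\begin{itemize}
\item[(i)] $\|h_{t_0}(t)-e^{-i(t-t_0)D}P_{>\nu}\phi(t_0)\|\lesssim\nu$ for all $t$;
\item[(ii)] $\|h_{t_0}(t)\|_\infty\lesssim\nu^4$ for $t\ge t_0+\nu^{-9}$;
\item[(iii)] $\langle\Pi_+(\Lambda-1)h_{t_0}(t),\phi(t)\rangle$ varies by $O(\nu)$ for $t_0+\nu^{-9}\le t\le T_*$.
\end{itemize}
In particular, by Bernstein's inequality, $\|e^{-i(t-t_0)D}\phi(t_0)\|_\infty\lesssim\nu$ for $t\ge t_0+\nu^{-9}$.
\end{lemma}

\section{A normal form and the negative energy component}

\subsection{The normal form}

Define
\[
\beta=\cD(1+\Lambda)^{-1},\qquad \mathsf c=\Big(\frac{\Lambda+1}{2\Lambda}\Big)^{1/2},\qquad U=\mathsf c\begin{pmatrix}1&-\beta^*\\ \beta&1\end{pmatrix}.
\]
Then $U$ is unitary and $U^*DU=\operatorname{diag}(\Lambda,-\Lambda)$. Put $(f,w)^T=e^{it}U^*\phi$. By \eqref{phi},
\begin{equation}\label{fw}
\begin{aligned}
i\partial_tf&=(\Lambda-1)f+\cN_+(f,w)+O_{L^2}(\mu^\infty),\\
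i\partial_tw&=-(\Lambda+1)w+\cN_-(f,w)+O_{L^2}(\mu^\infty),
\end{aligned}
\end{equation}
where, with $u=\mathsf c(f-\beta^*w)$ and $v=\mathsf c(\beta f+w)$,
\begin{equation}\label{Npm}
\cN_+=-\mathsf c\big(\cC(u)+\beta^*\cC(v)\big),\qquad \cN_-=-\mathsf c\big(\cC(v)-\beta\,\cC(u)\big).
\end{equation}

A \emph{monomial} of degree $p$ with $j$ derivatives is an expression built from $p$ copies of $f$ or $\bar f$ by multiplication, by Fourier multipliers with smooth symbols independent of $\mu$, and by $j$ partial derivatives. Its \emph{weight} is $p+j-1$. Let $\cP_m$ be the set of finite sums of monomials of odd degree and weight at least $m$. By Taylor's formula, a symbol vanishing to order $j$ at the origin counts as $j$ derivatives.

Let $\cF$ be the set of functions of vorticity $\ell$ with Fourier support in $B_{4\rho}$ and $\|f\|^2\le9\cM$. When a monomial is evaluated on $\cF$, all intermediate functions have frequencies $O(\rho)$. We may therefore take all symbols in $C_c^\infty$, so that the multipliers are bounded on every $L^q$ and H\"older's inequality applies as for ordinary products. Each derivative gives a factor $\rho$, and $\|f\|_\infty\lesssim\rho$. Hence $\|S(f)\|\lesssim\rho^m$ for $S\in\cP_m$. If all monomials of $S$ have degree at least three, then
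\begin{equation}\label{lip}
\|S(f)\|_1\lesssim1,\qquad\|S(f)-S(\tilde f)\|\lesssim\|f-\tilde f\|_\infty,\qquad \|S'(f)[h]\|_1\lesssim\|h\|_\infty ,
\end{equation}
where $S'$ is the real derivative.

We look for an almost invariant graph $w=S(f)$. Its vector field and its residual are
\[
X_S=(\Lambda-1)f+\cN_+(f,S),\qquad \cR_S=-(\Lambda+1)S+\cN_-(f,S)-iS'(f)[-iX_S].
\]

\begin{lemma}\label{Lnf}
For each $n\ge1$ there is $S\in\cP_3$, with all monomials of degree at least three, which maps vorticity $\ell$ to vorticity $\ell+1$ and satisfies
\[
S-\tfrac14\cD\,\cC(f)\in\cP_5,\qquad \cR_S\in\cP_{2n+3}.
\]
\end{lemma}

\begin{proof}
Put $S_0=0$ and $S_{n+1}=S_n+(\Lambda+1)^{-1}\cR_{S_n}$. By \eqref{Npm}, $\cR_{S_0}=\frac12\cD\cC(f)$ modulo $\cP_5$. Suppose that $\cR_{S_n}\in\cP_m$. The linear term in the increment $S_{n+1}-S_n\in\cP_m$ cancels $\cR_{S_n}$. Every other occurrence of the increment in $\cR_{S_{n+1}}$ is inside a cubic expression or is differentiated in a direction belonging to $\cP_2$. So $\cR_{S_{n+1}}\in\cP_{m+2}$. All operations commute with the action of rotations on spinors, which gives the statement on vorticity.
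\end{proof}

\subsection{Decay of the remainder}

Put $g=w-S(f)$, so that $\|g\|\le\sqrt\cM+1$. From \eqref{fw},
\begin{align*}
i\partial_tg={}&-(\Lambda+1)g+\cR_S+\big[\cN_-(f,S+g)-\cN_-(f,S)\big]\\
&-iS'(f)\big[-i\big(\cN_+(f,S+g)-\cN_+(f,S)\big)\big]+O_{L^2}(\mu^\infty).
\end{align*}
Expand the first bracket by \eqref{Npm}. Each term other than $-\cC(g)$ contains a factor $g$, and also contains $\beta$, $\beta^*$, $\mathsf c-1$ or $S(f)$. Put that factor $g$ in $L^\infty$ and the other two factors in $L^2$. The $L^1$ norm of the term is then $O(\rho\|g\|_\infty)$. By \eqref{lip}, the term containing $S'$ obeys the same bound. Therefore $G=\overline{e^{-it}g}$ solves the defocusing equation
\begin{equation}\label{G}
i\partial_tG=\Lambda G+\cC(G)+e_1+e_2,\qquad \|e_1\|_1\lesssim\rho\|G\|_\infty,\qquad\|e_2\|\lesssim\rho^{2n},
\end{equation}
in which every term has frequencies $O(\rho)$. The factor $\rho$ in the bound for $e_1$ is where the on-site structure is used: there is no potential $|f|^2$ in \eqref{G}.

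\begin{proposition}\label{Pg}
Fix $b\ge1$. If $n$ is fixed and large enough, then $\|g(t)\|_\infty\lesssim\mu^b$ for $T_*/2\le t\le T_*$.
\end{proposition}

The proof is in Appendix B. For the remainder of the main text we put $\nu=\mu^5$, and we fix $n$ such that $\rho^{2n}\le\nu^{22}$ and Proposition \ref{Pg} holds with $b=110$. Let $\chi=U(f,S(f))^T$. On $[T_*/2,T_*]$ we obtain from \eqref{fw} and Lemma \ref{Lnf}
\begin{equation}\label{closed}
i\partial_tf=X_S(f)+O_{L^2}(\nu^{22}),\qquad i\partial_t\chi=(D-1)\chi+N_0(\chi)+O_{L^2}(\nu^{22}).
\end{equation}

\section{Relativistic corrections and the arrest of collapse}

\subsection{Coercivity and localization}

For a spinor $\chi=(u,v)^T$ define the energy and the virial functional by
\[
\cE(\chi)=\langle\chi,(D-1)\chi\rangle-\tfrac12\big(\|u\|_4^4+\|v\|_4^4\big),\qquad
\cV(\chi)=2\re\langle v,\cD u\rangle-\big(\|u\|_4^4+\|v\|_4^4\big).
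\]
For $f\in\cF$ we write $\cE[f]$ and $\cV[f]$ for their values at $U(f,S(f))^T$. The next two lemmas are proved in Appendix C. The first is the relativistic improvement of \eqref{GN}.

\begin{lemma}\label{Lco}
There are $c,C>0$ such that, if $f\in\cF$ and $\|f\|^2\le M_\ell+\eta'$ with $\eta'\ge0$, then
\[
\min\{\cE[f],\cV[f]\}\ge c\|\Delta f\|^2-C\eta'^2,\qquad \cE[f]\le\tfrac12\cV[f]+C\|\Delta f\|^2 .
\]
\end{lemma}

Fix smooth radial functions $\zeta,\tilde\zeta\ge0$ with $\zeta^2+\tilde\zeta^2=1$, $\zeta=1$ on $B_1$ and $\zeta=0$ outside $B_2$. Put $\zeta_R=\zeta(\cdot/R)$, $\tilde\zeta_R=\tilde\zeta(\cdot/R)$ and $f_R=P_{\le2\rho}(\zeta_Rf)$.

\begin{lemma}\label{Lloc}
Let $f\in\cF$ have Fourier support in $B_{2\rho}$, and let $\rho^{-2}\le R_0\le R/2$. Then $\|f-f_R\|_\infty\lesssim R^{-1/2}$. For every monomial $\mathfrak m$ of degree at least three, $\|(1-\zeta_R)\mathfrak m(f)\|\lesssim R^{-1/2}$. Moreover,
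\begin{align}
\cV\big(\zeta_RU(f,S(f))^T\big)&=\cV[f_R]+O(R^{-1/2}),\label{loc1}\\
\cV[f_R]&=\cV[f_{R_0}]+\cK_2(\tilde\zeta_{R_0}\zeta_R\nabla f)+O(R_0^{-1/2}),\label{loc2}\\
\cE[f]&=\cE[f_{R_0}]+\cK_1(\tilde\zeta_{R_0}\nabla f)+O(R_0^{-1/2}),\label{loc3}
\end{align}
where $\cK_1,\cK_2$ are quadratic forms with $\frac14\|W\|^2\le\cK_i(W)\le\|W\|^2$.
\end{lemma}

\subsection{Proof of Theorem \ref{T2}}

Set
\[
R_0=\nu^{-2},\qquad\tau=\nu^{-9},\qquad R=\nu^{-20},\qquad I=[T_*-\nu^{-21},T_*],\qquad\omega=\eta^2+\nu=o(\mu^4).
\]
By \eqref{closed}, $\cE[f(t)]$ varies by $O(\nu)$ on $I$. We have $\|[U^*,\zeta_{R_0}]\|_{L^2\to L^2}\lesssim R_0^{-1}$ and $\|\zeta_{R_0}(\psi-\phi)\|=O(\mu^\infty)$. So the last hypothesis in \eqref{hyp} gives
\begin{equation}\label{mass}
\|f_{R_0}(t)\|^2\le M_\ell+\eta+O(\nu)\qquad\text{on }I .
\end{equation}

\medskip\noindent\textbf{Step 1} (a time at which the core has small energy).
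Let $\mathbf a(x)=\alpha(r)x/r$ with $\alpha(r)=\int_0^r\zeta_R^2$, and let $\mathsf A=-i(\mathbf a\cdot\nabla+\frac12\operatorname{div}\mathbf a)$. Then $|\langle\chi,\mathsf A\chi\rangle|\lesssim R$. Writing $\chi=(u,v)^T$, we get from \eqref{closed}
\[
\frac d{dt}\langle\chi,\mathsf A\chi\rangle=\sum_{j,k=1}^2\int\partial_j\mathbf a_k\,\re(-i\chi^*\sigma_j\partial_k\chi)\,dx-\frac12\int\operatorname{div}\mathbf a\,(|u|^4+|v|^4)\,dx+O(R\nu^{22}).
\]
Here $\nabla\mathbf a=\zeta_R^2I_2+(\alpha/r-\zeta_R^2)e_\theta\otimes e_\theta$. The second matrix is bounded and vanishes on $B_R$. It meets only the angular derivative of $\chi$, which is $O(|\chi|/r)$, so it contributes $O(R^{-1})$. The first matrix gives the quadratic part of $\cV(\zeta_R\chi)$. The quartic terms differ from those of $\cV(\zeta_R\chi)$ only outside $B_R$, and hence by $O(R^{-1})$, by \eqref{rad}. Integrating over $I$ and using \eqref{loc1}, we find
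\begin{equation}\label{vir}
\frac1{|I|}\int_I\cV[f_R(t)]\,dt\le C\nu .
\end{equation}
Define the nonnegative function
\[
\Gamma(t)=\big(\cE[f_{R_0}(t)]\big)_++\|\tilde\zeta_{R_0}\zeta_R\nabla f(t)\|^2 .
\]
By Lemma \ref{Lco}, \eqref{mass} and \eqref{loc2}, $c\,\Gamma\le\cV[f_R]+C\omega$. So the mean of $\Gamma$ over $I$ is $O(\omega)$. By Fubini's theorem there is $t_1$ in the second half of $I$ such that, with $J=[t_1-2\tau,t_1-\tau]$,
\begin{equation}\label{good}
\Gamma(t_1)+\frac1\tau\int_J\Gamma(t_0)\,dt_0\lesssim\omega .
\end{equation}

\medskip\noindent\textbf{Step 2} (removal of the radiation).
Put $L=\Lambda-1$. Let $h(t)$ be the first component of $e^{it}U^*\,\tau^{-1}\int_Jh_{t_0}(t)\,dt_0$, with $h_{t_0}$ from Lemma \ref{Lout}. Then $i\partial_th=Lh$ and
\begin{equation}\label{h}
h(t_1)=\frac1\tau\int_Je^{-i(t_1-t_0)L}P_{>\nu}f(t_0)\,dt_0+O_{L^2}(\nu).
\end{equation}
On $[t_1,T_*]$ we have $\|h\|_\infty\lesssim\nu^4$, and $\langle Lh,f\rangle$ varies by $O(\nu)$.

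Let $z=f-h\in\cF$. The quadratic part of $\cE[f]$ is $\langle f,Lf\rangle$. The remaining terms have degree at least four, so they are Lipschitz on $\cF$ with respect to the $L^\infty$ norm. Thus
\[
\cE[z]=\cE[f]-2\re\langle Lh,f\rangle+\langle Lh,h\rangle+O(\nu),
\]
and $\cE[z]$ varies by $O(\nu)$ on $[t_1,T_*]$. Also $\|z_{R_0}-f_{R_0}\|\lesssim R_0\nu^4\le\nu$ there, and $\cE[\,\cdot\,]$ is Lipschitz on $\cF$ with respect to the $L^2$ norm. Applying \eqref{loc3} to $z$ at the times $T_*$ and $t_1$, we obtain
\begin{equation}\label{mono}
\cE[f_{R_0}(T_*)]\le\cE[z(t_1)]+C\nu\le\Gamma(t_1)+\|\tilde\zeta_{R_0}\nabla z(t_1)\|^2+C\nu .
\end{equation}

\medskip\noindent\textbf{Step 3} (the exterior energy of $z$).
Put $W=\nabla f$. Differentiate \eqref{h} in $x$ and split
\[
W(t_0)=\zeta_{R_0}W(t_0)+(\zeta_R-\zeta_{R_0})W(t_0)+(1-\zeta_R)W(t_0).
\]
By the dual local energy estimate \eqref{hom} of Appendix A, the first piece contributes at most $C\nu^{-1}\tau^{-1}(\tau R_0)^{1/2}\lesssim\nu$ in $L^2$. Since $0\le\zeta_R-\zeta_{R_0}\le\tilde\zeta_{R_0}\zeta_R$, the second contributes $O(\omega^{1/2})$, by \eqref{good}.

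For the third piece, note that
\[
\|P_{\le\nu}(1-\zeta_R)W\|\lesssim\|P_{\le\nu}W\|+(\nu R)^{-1}\lesssim\nu ,
\]
so the projection $P_{>\nu}$ may be dropped. By \eqref{closed}, Lemma \ref{Lloc} and $\|[L,\zeta_R]\|_{L^2\to L^2}\lesssim R^{-1}$, we have $(i\partial_t-L)((1-\zeta_R)W)=O_{L^2}(R^{-1/2})$. As $\tau R^{-1/2}=\nu$, the third piece contributes $(1-\zeta_R)W(t_1)+O_{L^2}(\nu)$. Altogether
\[
\nabla z(t_1)=\zeta_RW(t_1)+O_{L^2}(\omega^{1/2}),
\]
and \eqref{good} gives $\|\tilde\zeta_{R_0}\nabla z(t_1)\|^2\lesssim\omega$.

\medskip\noindent\textbf{Step 4} (the contradiction).
By \eqref{mono}, $\cE[f_{R_0}(T_*)]\le C\omega$. Lemma \ref{Lco}, \eqref{mass} and Agmon's inequality give
\[
\|f_{R_0}(T_*)\|_\infty^4\lesssim\|\Delta f_{R_0}(T_*)\|^2\lesssim\omega=o(\mu^4).
\]
By Lemma \ref{Lloc}, $\|f(T_*)\|_\infty=o(\mu)$. Finally, $\|S(f)\|_\infty\lesssim\|f\|_\infty^3$, $\|g\|_\infty\lesssim\nu^{22}$ and $\|\psi-\phi\|_\infty=O(\mu^\infty)$. Hence $\|\psi(T_*)\|_\infty=o(\mu)$, which contradicts \eqref{hit}. \hfill$\square$

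\section{Conclusion}

For the two-dimensional NLDE with on-site or nearly on-site coupling, we have shown that equivariant solutions of slightly supercritical charge are globally regular when the speed of light is large. In particular, the lifespan of the NLDE need not converge to that of its nonrelativistic limit. For the data of Corollary \ref{Cor}, the existence hypothesis $T<T^*$ in error estimates such as those of \cite{BCJY} holds on the whole plane for every $T$. The accompanying $\eps$-uniform bounds fail as soon as $T\ge T_0$, and \eqref{amp} is what replaces the bound on the amplitude.

The result has three restrictions. Equivariance is used to control radiation far from the core. The excess charge is small, as it is in the Merle--Rapha\"el theory of \eqref{NLS}. The Soler coupling $\lambda=1$ is not covered, because \eqref{G} would then contain a scale-critical potential $|f|^2$. We have not removed any of these restrictions, and we do not identify the limit of $\Phi$ after the time $T_0$.

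\appendix
\section{Proofs of the estimates in Section 3}

\subsection{Proof of Lemma \ref{Lext}}

The bound $R\mu^2$ follows from (A), so we may assume $R\ge16$. Write
\[
\psi=r^{-1/2}\big(e^{i\ell\theta}Y_1,\ ie^{i(\ell+1)\theta}Y_2\big)^T .
\]
Then $Y(t,r)$ solves the one-dimensional equation
\[
i\partial_tY=(i\sigma_2\partial_r+\sigma_3)Y+\frac{\ell+1/2}r\sigma_1Y+\frac1rN(Y).
\]
On the interval $(R/4,2R)$, charge conservation and (B) give
\[
\|Y\|_{L^2}\lesssim1,\qquad\|Y\|_{H^1}\lesssim R^{1/16},\qquad\|Y\|^2_{L^\infty}\lesssim R^{1/16}.
\]
Multiply $Y$ by a cutoff at scale $R$, supported in this interval and equal to one on $[R/2,R]$. The product solves the free Dirac equation on the line with a source of size $O(R^{-1+1/8})$ in $H^1$. The free flow is a combination of $e^{\pm it\langle\partial_r\rangle}$, which map $H^1(\R)$ to $L^4_tL^\infty_r$ by the one-dimensional Klein--Gordon Strichartz estimate. Hence $\|Y\|_{L^4(J;L^\infty(R/2,R))}\lesssim R^{1/8}$, and
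\[
\int_J\|\psi\|^2_{L^\infty(A_R)}dt\lesssim R^{-1}R^{1/2}R^{1/4}=R^{-1/4}.
\]
This is \eqref{ext} for $k=\infty$. For $k\ge\mu$ and $x\in A_R$, the decay of the kernel of $P_{\le k}$ gives
\[
|P_{\le k}\psi(x)|\lesssim\|\psi\|_{L^\infty(B_{2R}\setminus B_{R/4})}+\mu(kR)^{-1}.
\]
The last term is at most $R^{-1}$, and \eqref{ext} follows. \hfill$\square$

\subsection{Linear estimates}

For dyadic $R\ge1$, let $J$ run over the intervals $[jR,(j+1)R)$, $j\in\mathbb Z$, and put
\[
\|F\|_{X_R}^2=\sum_J\|F\|^2_{L^\infty(J;L^2(B_R))},\qquad\|F\|_{Y_R}^2=\sum_J\|F\|^2_{L^1(J;L^2(B_R))}.
\]
These norms are in duality.

\begin{lemma}\label{Llin}
Let $k>0$ and $\bar k=\min\{k,1\}$. Let $m$ be a matrix symbol supported in $|\xi|\ge k$ with $|\partial^\alpha m|\lesssim|\xi|^{-|\alpha|}$. For every fixed $j\ge1$,
\begin{equation}\label{vel}
\|1_B\,m(\nabla)e^{-itD}\,1_B\|_{L^2\to L^2}\lesssim(\bar k^2|t|)^{-j},\qquad B=B_{\bar k|t|/4}.
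\end{equation}
For dyadic $R,R'\ge1$ and $F$ supported in $\R\times B_{R'}$,
\begin{gather}
\|P_{>k}e^{-itD}\varphi\|_{X_R}\lesssim\bar k^{-1}\|\varphi\|,\qquad
\Big\|\int P_{>k}e^{isD}F(s)\,ds\Big\|\lesssim\bar k^{-1}\|F\|_{Y_{R'}},\label{hom}\\
\Big\|\int_{s<t}P_{>k}e^{-i(t-s)D}F(s)\,ds\Big\|_{X_R}\lesssim\bar k^{-3}\|F\|_{Y_{R'}}.\label{inh}
\end{gather}
The same estimates hold with $\Lambda$ in place of $D$.
\end{lemma}

\begin{proof}
Write $e^{-itD}=\sum_\pm e^{\mp it\Lambda}\Pi_\pm$. For $|x|\le\bar k|t|/2$ and $|\xi|\ge k$, the gradient of $x\cdot\xi\mp t\langle\xi\rangle$ has length at least $c|t||\xi|/\langle\xi\rangle$. Integrating by parts, the piece $|\xi|\sim k'$ of the kernel is $O\big(k'^2(|t|k'^2/\langle k'\rangle)^{-j-2}\big)$. The sum over dyadic $k'\gtrsim k$ is $O(\bar k^2(\bar k^2|t|)^{-j-2})$. Multiplying by the area of $B$ proves \eqref{vel}.

Call two intervals of length $R$ \emph{near} if their distance is less than $4R/\bar k^2$, and \emph{far} otherwise. Each interval has $O(\bar k^{-2})$ near ones. For far intervals at distance $d$, \eqref{vel} bounds the propagator, localized to $B_R$ on both sides, by $C(\bar k^2d)^{-2}$. The sum of these bounds is $O(\bar k^{-2}R^{-2})$. Take $R=R'$, expand the square of the second norm in \eqref{hom}, and apply Schur's test. This proves the second inequality in \eqref{hom}, and the first is its dual.

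For \eqref{inh}, suppose first that $R\ge R'$, and split $F$ over intervals $J'$ of length $R$. At times in an interval near $J'$, the contribution of $1_{J'}F$ is at most $C\bar k^{-1}\|1_{J'}F\|_{Y_{R'}}$ in $L^2$, by \eqref{hom}. At times in a far interval it is at most
\[
C(\bar k^2d)^{-2}\|1_{J'}F\|_{L^1L^2}\le C(\bar k^2d)^{-2}R^{1/2}\|1_{J'}F\|_{Y_{R'}}
\]
in $L^2(B_R)$. Schur's test gives \eqref{inh}. The same proof applies to the integral over $s>t$, so the case $R<R'$ follows by duality.
\end{proof}

\subsection{Proof of Proposition \ref{Pfreq}}

\noindent\textbf{Step 1} (a recursion in the frequency).
Fix a dyadic number $\Theta\ge1$ and put
\[
y(k)=\sup\big\{\|1_IP_{>k}\psi\|_{X_R}:\ R\le\Theta,\ I\subset[0,T_*]\text{ an interval},\ |I|\le\Theta\big\}.
\]
Charge conservation gives $y(k)\lesssim\Theta^{1/2}$. We claim that for $k\ge8\mu$,
\begin{equation}\label{rec}
y(k)\lesssim\bar k^{-4}\big(\delta k^{-2}+\Theta^{-1/4}+\mu^{2/5}y(k/8)\big),
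\end{equation}
with a constant independent of $\Theta$ and $k$.

We have $P_{>k}N(\psi)=P_{>k}F$, where $F=N(\psi)-N(P_{\le k/8}\psi)$ satisfies
\[
|F|\lesssim\big(|\psi|^2+|P_{\le k/8}\psi|^2\big)\,|P_{>k/8}\psi| .
\]
Use the Duhamel formula from time zero. By \eqref{hom} and \eqref{hyp}, the free wave contributes $O(\bar k^{-1}k^{-2}\delta)$. Let $t_1$ be the left endpoint of $I$, and put $d(s)=\bar k(t_1-s)/4$. Split the source $F(s,x)$, $0\le s\le\sup I$, into three regions.

(a) $|x|\le\Theta$ and $d(s)\le\Theta$. These times are covered by $O(\bar k^{-1})$ intervals of length $\Theta$. By \eqref{ext}, the part supported in $A_{R'}$ has $Y_{R'}$ norm at most $C\bar k^{-1}b_{R'}y(k/8)$. By \eqref{inh}, the total contribution is $O(\bar k^{-4}\mu^{2/5}y(k/8))$.

(b) $|x|>\max\{\Theta,d(s)\}$. An annulus $A_{R'}$ occurs only if $R'>\Theta$, and only during a time $O(R'/\bar k)$. By \eqref{ext} and charge conservation, the corresponding part of $F$ has $L^1L^2$ norm, and hence $Y_{R'}$ norm, at most $C\bar k^{-1}R'^{-1/4}$. The total contribution is $O(\bar k^{-4}\Theta^{-1/4})$.

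(c) $|x|\le d(s)$ and $d(s)>\Theta$. For $t\in I$, both this region and $B_\Theta$ lie in $B_{\bar k(t-s)/4}$. By \eqref{vel}, the contribution to $L^\infty(I;L^2(B_\Theta))$ is at most
\[
C\int_{4\Theta/\bar k}^\infty(\bar k^2s')^{-2}ds'\lesssim\bar k^{-3}\Theta^{-1}.
\]
So the contribution to $X_R$ is $O(\bar k^{-3}\Theta^{-1/2})$. This proves \eqref{rec}.

\medskip\noindent\textbf{Step 2} (iteration).
Let $k_j=8^j\mu^{1/20}$. For small $\mu$ and $j\ge1$, \eqref{rec} gives
\[
y(k_j)\le C\mu^{-1/5}\big(\delta k_j^{-2}+\Theta^{-1/4}\big)+\mu^{1/6}y(k_{j-1}).
\]
Iterating down to $k_0$, we get $y(k_j)\lesssim\mu^{-1}(\delta k_j^{-2}+\Theta^{-1/4})+\mu^{j/6}\Theta^{1/2}$, uniformly in $j$. Take for $\Theta$ the dyadic number $\Theta_j\in[\mu^{-j/6},2\mu^{-j/6})$. Then on $[0,T_*]$,
\[
\|P_{>k_j}\psi(t)\|_{L^2(B_{\Theta_j})}\lesssim a_j:=\mu^{-1}\big(\delta k_j^{-2}+\mu^{j/24}\big).
\]
The piece $\psi_j=(P_{>k_j}-P_{>k_{j+1}})\psi$ obeys the same bound. It is unchanged by convolution with a fixed Schwartz kernel rescaled to length $1/k_j$. Use this on $B_{\Theta_j/2}$, and use \eqref{rad} outside that disc. We obtain
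\[
\|\psi_j\|_\infty+\|\nabla\psi_j\|_{L^2(B_{\Theta_j/2})}\lesssim k_j\big(a_j+(k_j\Theta_j)^{-1/2}\big)\lesssim k_ja_j .
\]
Summing over $j\ge j_0$ gives, uniformly in $j_0\ge1$,
\begin{equation}\label{tail}
\|P_{>k_{j_0}}\psi\|_\infty+\|\nabla P_{>k_{j_0}}\psi\|_{L^2(B_{\Theta_{j_0}/2})}\lesssim\mu^{-2}\big(\delta+\mu^{j_0/25}\big).
\end{equation}
For each fixed $j_0$ we eventually have $2k_{j_0}\le\rho/8$. Thus \eqref{tail} implies $\|P_{>\rho/8}\psi\|_\infty=O(\mu^\infty)$.

Given $R\ge1$, let $j_0$ be the least integer with $j_0\ge100$ and $\Theta_{j_0}\ge2R$. For small $\mu$ we have $8^{j_0}\lesssim R^{1/16}$. Hence
\[
\|\nabla\psi\|_{L^2(B_R)}\lesssim k_{j_0}+\mu^2\lesssim\mu^{1/20}R^{1/16},
\]
which improves (B). \hfill$\square$

\subsection{Proof of Lemma \ref{Lout}}

Let $t'\in\R$, and let $E$ be the set of $s\in[0,T_*]$ with $|s-t'|\ge\nu^{-9}$. An annulus $A_R$ meets $\{|x|\ge\nu|s-t'|/4\}$, $s\in E$, only if $R\ge\nu^{-8}/4$, and only during a time $O(R/\nu)$. Therefore \eqref{ext} gives
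\begin{equation}\label{cone}
\int_E\|\psi(s)\|^2_{L^\infty(|x|\ge\nu|s-t'|/4)}\,ds\lesssim\nu^{-1}(\nu^{-8})^{-1/4}=\nu .
\end{equation}
Put $t_1=t_0+\nu^{-9}$ and define
\[
h_{t_0}(t)=-i\int_0^{t_0}e^{-i(t-s)D}P_{>\nu}P_{\le\rho}\big[1_{\{|x|\le\nu(t_1-s)/4\}}N(\psi(s))\big]\,ds .
\]
Compare this with the Duhamel formula for $P_{>\nu}\phi(t_0)$. The omitted datum is $O_{L^2}(\delta/\nu)$. The omitted source is $O(\nu)$ in $L^1L^2$, by \eqref{cone} with $t'=t_1$. This proves (i), and it shows that $\|h_{t_0}\|\le\sqrt\cM+O(\nu)$.

Let $m$ be either the identity or $\Pi_+(\Lambda-1)P_{\le\rho}$. For $t\ge t_1$, estimate \eqref{vel} with $j=3$ gives
\begin{equation}\label{inside}
\|m\,h_{t_0}(t)\|_{L^2(|x|\le\nu(t-t_0)/4)}\lesssim\nu^{-6}(t-t_0)^{-2}.
\end{equation}
The wave $h_{t_0}$ is unchanged by convolution with a fixed Schwartz kernel. So \eqref{inside} gives (ii) on $B_{\nu^{-8}/8}$, and \eqref{rad} gives (ii) outside that disc.

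For (iii), take the second choice of $m$. The pairing equals $\langle m\,h_{t_0},\psi\rangle$, and its time derivative has modulus $|\langle m\,h_{t_0},N(\psi)\rangle|$. By \eqref{inside}, this is at most a constant times
\[
\nu^{-6}(t-t_0)^{-2}+\|\psi(t)\|^2_{L^\infty(|x|\ge\nu(t-t_0)/4)}.
\]
Its integral over $[t_1,T_*]$ is $O(\nu)$, by \eqref{cone} with $t'=t_0$. \hfill$\square$

\section{Proof of Proposition \ref{Pg}}

We use the following theorem of Killip, Stovall and Visan \cite{KSV}, whose defocusing case rests on \cite{Dod}.

\medskip
\noindent\emph{For every $E$ there is $C(E)$ such that each real solution of $y_{tt}-\Delta y+y+y^3=0$ on $\R^2$, with data in $H^1\times L^2$ and energy at most $E$, is global and satisfies $\|y\|_{L^4(\R\times\R^2)}\le C(E)$.}
\medskip

We also use two standard linear estimates; see \cite[Section 2]{KSV}. The first is
\begin{equation}\label{KGS}
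\|Z\|_{L^4_{t,x}}+\|Z\|_{L^\infty H^{1/2}}\lesssim\|Z(t_0)\|_{H^{1/2}}+\|\Lambda(i\partial_t-\Lambda)Z\|_{L^{4/3}_{t,x}} .
\end{equation}
The second is that, for functions with frequencies at most one,
\begin{equation}\label{disp}
\|e^{-it\Lambda}\varphi\|_p\lesssim\langle t\rangle^{-1+2/p}\|\varphi\|_{p'},\qquad2\le p\le\infty .
\end{equation}
For such functions \eqref{disp} implies the homogeneous and inhomogeneous Strichartz estimates in $L^q_tL^p_x$ for $1/q+1/p=1/2$, $q>2$.

In this appendix $\nu=\mu^{5b}$ and $\Theta=\nu^{-40}$. Fix $n$ so large that $\Theta^2\rho^{2n}\le\nu$. Fix $p\ge8$ so large that $\rho\,\Theta^{2/p}\to0$, and define $q$ by $1/q+1/p=1/2$. Let $t_e\in[T_*/2,T_*]$ and $I=[t_e-\Theta,t_e]$. By \eqref{G}, Bernstein's inequality and H\"older's inequality in time, on any subinterval of $I$,
\begin{equation}\label{e1}
\|e_1\|_{p'}\lesssim\rho\|G\|_p,\qquad\|e_1\|_{L^{q'}L^{p'}}\lesssim\rho\,\Theta^{2/p}\|G\|_{L^qL^p}.
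\end{equation}

\medskip\noindent\textbf{Step 1} (a space-time bound).
We claim that
\begin{equation}\label{Str}
\|G\|_{L^4(I\times\R^2)}+\|G\|_{L^p(I;L^q)}\lesssim1 .
\end{equation}
Let $C_0$ be a constant depending only on $\cM$, chosen below. Suppose that $\|G\|_{L^4_{t,x}}\le C_0+1$ on an initial segment of $I$. Strichartz estimates and \eqref{e1} bound $G$ there in $L^qL^p$ and in $L^pL^q$. They also show that the Duhamel integral of $e_1+e_2$ is $o(1)$ in $L^4_{t,x}\cap L^\infty L^2$. Subtract this integral from $G$ and call the result $G_1$. Then
\[
(i\partial_t-\Lambda)G_1=\cC(G),\qquad\|G_1\|_\infty\lesssim\rho,\qquad\|(i\partial_t-1)G_1\|_{L^4_{t,x}}\lesssim\rho^2 .
\]
For $j+k=3$ it follows that
\[
(i\partial_t-\Lambda)\big(G_1^j\bar G_1^k\big)=(j-k-1)G_1^j\bar G_1^k+o(1)\quad\text{in }L^{4/3}_{t,x}.
\]
Put
\[
Z=G_1+\tfrac16G_1^3-\tfrac12|G_1|^2\bar G_1-\tfrac1{12}\bar G_1^3 .
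\]
Then $Z-G=o(1)$ in $L^4_{t,x}\cap L^\infty L^2$. Since
\[
\tfrac83(\re G_1)^3=\cC(G_1)+\tfrac13G_1^3+|G_1|^2\bar G_1+\tfrac13\bar G_1^3
\]
and all frequencies are $O(\rho)$, we obtain
\[
\Lambda(i\partial_t-\Lambda)Z=\tfrac83(\re Z)^3+o(1)\quad\text{in }L^{4/3}_{t,x}.
\]
Let $Z_*$ solve this equation without the error term, with the same value as $Z$ at the left endpoint of $I$. Then $y=\sqrt{8/3}\,\re Z_*$ solves the defocusing Klein--Gordon equation, with energy bounded in terms of $\cM$. The quoted theorem and \eqref{KGS} give $\|Z_*\|_{L^4_{t,x}}\le C_0$, which defines $C_0$.

Divide the segment into $O(1)$ intervals on which $Z$ and $Z_*$ are small in $L^4_{t,x}$. Applying \eqref{KGS} to $Z-Z_*$ on these intervals in turn gives $\|Z-Z_*\|_{L^4_{t,x}}=o(1)$. Thus $\|G\|_{L^4_{t,x}}\le C_0+o(1)$ on the segment. By continuity, \eqref{Str} holds on all of $I$.

\medskip\noindent\textbf{Step 2} (a time at which the free evolution is small).
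By \eqref{Str}, the first half of $I$ contains an interval $[t_0,t_1]$ of length $\nu^{-9}$ on which $\|G\|^4_{L^4_{t,x}}\lesssim\nu^{-9}/\Theta$. By Bernstein's and H\"older's inequalities,
\[
\int_{t_0}^{t_1}\|G\|_\infty\,dt\lesssim\nu^{-9}\Theta^{-1/4}=\nu .
\]
Since $\|\cC(G)+e_1\|\lesssim\|G\|_\infty$, equation \eqref{G} gives
\[
G(t_1)=e^{-i(t_1-t_0)\Lambda}G(t_0)+O_{L^2}(\nu).
\]
Now $\bar G(t_0)$ is the second component of $U^*\phi(t_0)$ minus $e^{-it_0}S(f(t_0))$. For $t\ge t_1$, the free evolution of the first of these is $O(\nu)$ in $L^\infty$, by Lemma \ref{Lout}. That of the second is $O(\nu^9)$, by \eqref{lip} and \eqref{disp}. Hence $G_0(t)=e^{-i(t-t_1)\Lambda}G(t_1)$ satisfies $\|G_0(t)\|_\infty\lesssim\nu$ for $t\ge t_1$.

Let $\vartheta=\frac12+\frac2p\in(\frac12,\frac34]$. Interpolating with the Strichartz norm $L^{4\vartheta}_tL^{p\vartheta}_x$, we get
\[
\|G_0\|_{L^4([t_1,t_e];L^p)}\lesssim\nu^{1/4}.
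\]

\medskip\noindent\textbf{Step 3} (propagation of smallness).
By \eqref{G}, \eqref{disp} and \eqref{e1}, for $t\in[t_1,t_e]$,
\[
\|G(t)\|_p\le\|G_0(t)\|_p+C\int_{t_1}^t(t-s)^{-1+2/p}\big(\|G(s)\|_q^2+\rho\big)\|G(s)\|_p\,ds+C\Theta\rho^{2n}.
\]
The function $\|G\|_q^2+\rho$ is bounded in $L^{p/2}(I)$, by \eqref{Str} and the choice of $p$. By the H\"older and Hardy--Littlewood--Sobolev inequalities, the integral operator acting on $\|G(s)\|_p$ is bounded on $L^4_t$. Its norm is small on any interval where $\|G\|_q^2+\rho$ is small in $L^{p/2}$. Dividing $[t_1,t_e]$ into $O(1)$ such intervals, and then using Bernstein's inequality, we obtain
\[
\int_{t_1}^{t_e}\|G(t)\|_\infty^4\,dt\lesssim\nu .
\]
Since $\|\partial_tG\|_\infty\lesssim1$ by \eqref{G}, it follows that $\|G(t_e)\|_\infty^5\lesssim\nu=\mu^{5b}$. \hfill$\square$

\section{Proofs of the lemmas in Section 5}

\subsection{Proof of Lemma \ref{Lco}}

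Put $\kappa=\|\nabla f\|$ and $\gamma=\|\Delta f\|^2$. Consider the integral of a monomial of even degree $p$ with $j$ derivatives, where $p+j\ge7$. We claim that it is $O(\rho\gamma)$ on $\cF$. Distribute the derivatives by Leibniz's rule and apply H\"older's inequality. By Bernstein's inequality each surplus derivative or factor gives a factor $\rho$. What remains is one of
\[
\|\nabla^2f\|^2,\qquad\|\nabla^2f\|\,\|f\|_6^3,\qquad\|\nabla f\|_4^2\|f\|_4^2,\qquad\|f\|_6^6 .
\]
Each of these is $O(\gamma)$ by the Gagliardo--Nirenberg inequalities, which proves the claim.

For $(u,v)^T=U(f,S(f))^T$ we have $u=f+\frac18\Delta f$ modulo $\cP_4$, and $v=\mathsf c\beta f+\frac14\cD\cC(f)$ modulo $\cP_5$. Writing $\Xi=\re\langle\cC(f),\Delta f\rangle$, we find
\begin{align*}
\|u\|_4^4+\|v\|_4^4&=\|f\|_4^4+\tfrac12\Xi+O(\rho\gamma),\\
\langle\chi,(D-1)\chi\rangle=\langle f,(\Lambda-1)f\rangle-\langle S,(\Lambda+1)S\rangle&=\tfrac12\kappa^2-\tfrac18\gamma+O(\rho\gamma),\\
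2\re\langle v,\cD u\rangle=\langle f,-\Delta\Lambda^{-1}f\rangle-\tfrac12\Xi+O(\rho\gamma)&=\kappa^2-\tfrac12\gamma-\tfrac12\Xi+O(\rho\gamma).
\end{align*}
Put $H_4=-\frac18\gamma-\frac14\Xi$ and $L_a=H(f)+aH_4$, with $H$ as in \eqref{NLS}. Then
\begin{equation}\label{exp}
\cE[f]=L_1+O(\rho\gamma),\qquad\cV[f]=2L_2+O(\rho\gamma).
\end{equation}
Since $|H_4|\lesssim\gamma$, this gives the second assertion of the lemma.

The key observation is that $H_4$ is the derivative of $H$ at $f$ in the direction $\frac18\Delta f$. Thus, for $a\in\{1,2,3\}$ and $f^a=f+\frac a8\Delta f$,
\[
L_a=H(f^a)+O(\rho\gamma).
\]
Since $\gamma\le16\rho^2\kappa^2$, we have $\frac12\kappa^2\le\|\nabla f^a\|^2\le\kappa^2$ and
\[
\|f^a\|^2=\|f\|^2-\tfrac a4\kappa^2+\tfrac{a^2}{64}\gamma\le M_\ell+\eta'-\tfrac18\kappa^2 .
\]
By \eqref{GN}, $H(f^a)\ge\frac12\|\nabla f^a\|^2(1-\|f^a\|^2/M_\ell)$. Young's inequality now gives
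\begin{equation}\label{low1}
L_a\ge c\kappa^4-C\eta'^2-C\rho\gamma,\qquad a=1,2,3 .
\end{equation}
Moreover $|\Xi|\le\|f\|_6^3\gamma^{1/2}\lesssim\kappa^2\gamma^{1/2}$, so $-H_4\ge\gamma/16-C\kappa^4$. For $a=1,2$, the identity $L_a=L_3-(3-a)H_4$ and \eqref{low1} give
\begin{equation}\label{low2}
L_a\ge\gamma/16-C\kappa^4-C\eta'^2-C\rho\gamma .
\end{equation}
A fixed convex combination of \eqref{low1} and \eqref{low2} eliminates $\kappa^4$ and yields $L_a\ge c\gamma-C\eta'^2-C\rho\gamma$. With \eqref{exp} and $\rho\to0$, this proves the first assertion. \hfill$\square$

\subsection{Proof of Lemma \ref{Lloc}}

If a symbol has Lipschitz constant $A$, then its commutator with $\zeta_R$ or $\tilde\zeta_R$ has norm $O(A/R)$ on $L^2$, as one sees on the Fourier side. For a fixed symbol in $C_c^\infty$, the kernel representation gives the bound $O(1/R)$ on every $L^q$. Since $(\rho R)^{-1}\le R^{-1/2}$, it follows that
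\begin{equation}\label{fR}
\|f_R-\zeta_Rf\|+\|\nabla f_R-\zeta_R\nabla f\|\lesssim R^{-1/2}.
\end{equation}
By \eqref{rad}, $\|(1-\zeta_R)f\|_\infty\lesssim R^{-1/2}$. As $f-f_R=P_{\le2\rho}((1-\zeta_R)f)$, this gives the first assertion. For the second, commute $1-\zeta_R$ through the multipliers of $\mathfrak m$ onto one copy of $f$. Put that copy in $L^\infty$ and another in $L^2$.

These bounds and \eqref{lip} show that
\[
\|\zeta_RU(f,S(f))^T-U(f_R,S(f_R))^T\|\lesssim R^{-1/2}.
\]
Both spinors are bounded in $H^1\cap L^\infty$, and \eqref{loc1} follows.

The quadratic parts of $\cE[f]$ and $\cV[f]$ are $\cK_1(\nabla f)$ and $\cK_2(\nabla f)$, where $\cK_i(W)=\langle W,q_i(\nabla)W\rangle$ and
\[
q_1=\max\{(1+\langle\xi\rangle)^{-1},\tfrac14\},\qquad q_2=\max\{\langle\xi\rangle^{-1},\tfrac14\}.
\]
The maxima have no effect at the frequencies of $\cF$. The remaining terms have degree at least four. When $f$ or $f_R$ is replaced by $f_{R_0}$, they change by $O(R_0^{-1/2})$, by the first assertion. The commutator bound and $\zeta^2+\tilde\zeta^2=1$ give
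\[
\cK_i(W)=\cK_i(\zeta_{R_0}W)+\cK_i(\tilde\zeta_{R_0}W)+O(R_0^{-1}\|W\|^2).
\]
Apply this with $W=\zeta_R\nabla f$ and with $W=\nabla f$, and use \eqref{fR} and $\zeta_{R_0}\zeta_R=\zeta_{R_0}$. This proves \eqref{loc2} and \eqref{loc3}. \hfill$\square$

\begin{thebibliography}{99}\small
\bibitem{AZ} Ablowitz M J, Zhu Y. Nonlinear waves in shallow honeycomb lattices. SIAM J Appl Math, 2012, 72: 240--260
\bibitem{BCJY} Bao W, Cai Y, Jia X, Yin J. Error estimates of numerical methods for the nonlinear Dirac equation in the nonrelativistic limit regime. Sci China Math, 2016, 59: 1461--1494
\bibitem{BCY} Bao W, Cai Y, Yin J. Uniform error bounds of time-splitting methods for the nonlinear Dirac equation in the nonrelativistic regime without magnetic potential. SIAM J Numer Anal, 2021, 59: 1040--1066
\bibitem{BH} Bejenaru I, Herr S. The cubic Dirac equation: small initial data in $H^{1/2}(\R^2)$. Comm Math Phys, 2016, 343: 515--562
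\bibitem{BC} Borrelli W, Carlone R. Bifurcating standing waves for effective equations in gapped honeycomb structures. arXiv:2012.14680
\bibitem{CW} Cai Y, Wang Y. Uniformly accurate nested Picard iterative integrators for the nonlinear Dirac equation in the nonrelativistic regime. Multiscale Model Simul, 2022, 20: 164--187
\bibitem{CH} Candy T, Herr S. The massless and the non-relativistic limit for the cubic Dirac equation. arXiv:2308.12057
\bibitem{CHN} Candy T, Herr S, Nakanishi K. Global existence and scattering of large solutions of the cubic Dirac equation. arXiv:2611.27672
\bibitem{CKAS} Cuevas-Maraver J, Kevrekidis P G, Aceves A B, Saxena A. Solitary waves in a two-dimensional nonlinear Dirac equation: from discrete to continuum. arXiv:1703.00679
\bibitem{CKSCL} Cuevas-Maraver J, Kevrekidis P G, Saxena A, Comech A, Lan R. Stability of solitary waves and vortices in a 2D nonlinear Dirac model. Phys Rev Lett, 2016, 116: 214101
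\bibitem{Dod} Dodson B. Global well-posedness and scattering for the defocusing, $L^2$-critical, nonlinear Schr\"odinger equation when $d=2$. Duke Math J, 2016, 165: 3435--3516
\bibitem{DM} Dodson B, Murphy J. A new proof of scattering below the ground state for the 3D radial focusing cubic NLS. Proc Amer Math Soc, 2017, 145: 4859--4867
\bibitem{DZ} Dong S, Zhao J. Blow-up for a 3D cubic Dirac equation. arXiv:2612.24499
\bibitem{DLS} Dumas E, Lannes D, Szeftel J. Variants of the focusing NLS equation. Derivation, justification and open problems related to filamentation. arXiv:1405.7308
\bibitem{FP} Fibich G, Papanicolaou G. Self-focusing in the perturbed and unperturbed nonlinear Schr\"odinger equation in critical dimension. SIAM J Appl Math, 1999, 60: 183--240
\bibitem{FW} Foldy L L, Wouthuysen S A. On the Dirac theory of spin 1/2 particles and its non-relativistic limit. Phys Rev, 1950, 78: 29--36
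\bibitem{G} Glassey R T. On the blowing up of solutions to the Cauchy problem for nonlinear Schr\"odinger equations. J Math Phys, 1977, 18: 1794--1797
\bibitem{HC} Haddad L H, Carr L D. The nonlinear Dirac equation in Bose--Einstein condensates: foundation and symmetries. Phys D, 2009, 238: 1413--1421
\bibitem{HMM} Herr S, Maul\'en C, Mu\~noz C. Decay of solutions of nonlinear Dirac equations: the 2D case. arXiv:2602.00599
\bibitem{KSV} Killip R, Stovall B, Visan M. Scattering for the cubic Klein--Gordon equation in two space dimensions. Trans Amer Math Soc, 2012, 364: 1571--1631
\bibitem{KTV} Killip R, Tao T, Visan M. The cubic nonlinear Schr\"odinger equation in two dimensions with radial data. J Eur Math Soc, 2009, 11: 1203--1258
\bibitem{LMZ} Lemou M, M\'ehats F, Zhao X. Uniformly accurate numerical schemes for the nonlinear Dirac equation in the nonrelativistic limit regime. Commun Math Sci, 2017, 15: 1107--1128
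\bibitem{MNO} Machihara S, Nakanishi K, Ozawa T. Small global solutions and the nonrelativistic limit for the nonlinear Dirac equation. Rev Mat Iberoam, 2003, 19: 179--194
\bibitem{M} Merle F. Limit behavior of saturated approximations of nonlinear Schr\"odinger equation. Comm Math Phys, 1992, 149: 377--414
\bibitem{MR} Merle F, Rapha\"el P. The blow-up dynamic and upper bound on the blow-up rate for critical nonlinear Schr\"odinger equation. Ann of Math, 2005, 161: 157--222
\bibitem{Naj} Najman B. The nonrelativistic limit of the nonlinear Dirac equation. Ann Inst H Poincar\'e Anal Non Lin\'eaire, 1992, 9: 3--12
\bibitem{OT} Ogawa T, Tsutsumi Y. Blow-up of $H^1$ solution for the nonlinear Schr\"odinger equation. J Differential Equations, 1991, 92: 317--330
\bibitem{Tao} Tao T. On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation. Dyn Partial Differ Equ, 2004, 1: 1--48
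\bibitem{W} Weinstein M I. Nonlinear Schr\"odinger equations and sharp interpolation estimates. Comm Math Phys, 1983, 87: 567--576
\end{thebibliography}

\end{document}
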